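\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\D}{\,{\rm d}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inti}{int}
\numberwithin{equation}{section}

\title[The volume of large random polytopes]{The expected volume of large random polytopes is maximal in a simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 52A22, Secondary 52A40, 60D05}

\begin{document}

\begin{abstract}
Let $K$ be a convex body of volume one in $\R^d$, and let $K_{(n)}$ be the convex hull of $n$ independent uniform random points in $K$. An old conjecture asserts that the expected volume of $K_{(n)}$ is largest when $K$ is a simplex. We prove this in every dimension for all $n\ge n_0(d)$, where the threshold does not depend on $K$. Simplices are the only maximizers, and the inequality is stable. We deduce the result from an analogous inequality for Ulam floating bodies. By polarity, it yields an extremal property of simplices for circumscribed random polyhedra.
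\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with the question of which convex bodies are filled best by their random polytopes. Let $K$ be a convex body in $\R^d$, $d\ge2$, let $K_{(n)}$ be the convex hull of $n\ge d+1$ independent uniform random points in $K$, and put
\[ m_n(K):=\E\,V(K_{(n)})/V(K), \]
where $V$ is the volume. The behaviour of $m_n(K)$ for a fixed body and $n\to\infty$ is the subject of a large literature, surveyed by B\'ar\'any \cite{Ba}. Polarity carries results of this kind over to random polytopes circumscribed around a body, as in B\"or\"oczky, Fodor and Hug \cite{BFH} and Fodor, Hug and Ziebarth \cite{FHZ}.

The dependence on $K$ for fixed $n$ is harder to understand. The functional $m_n$ is affine invariant, and Groemer \cite{Gr} showed that ellipsoids minimize it. The \emph{simplex conjecture} states that simplices maximize it. For $n=d+1$ this is Sylvester's problem; see Marckert and Morin \cite{MM} for a recent account. In the plane, the conjecture was proved by Blaschke \cite{Bl} for $n=3$ and by Dalla and Larman \cite{DL} for all $n$, and Giannopoulos \cite{Gi} settled the case of equality. In higher dimensions, Dalla and Larman treated polytopes with $d+2$ vertices, and Campi, Colesanti and Gronchi \cite{CCG} found necessary conditions for a maximizer. The result closest to ours is due to B\'ar\'any and Buchta \cite{BB}: if $T$ is a simplex and $K$ is not, then
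\[ \liminf_{n\to\infty}\frac{1-m_n(K)}{1-m_n(T)}\ge 1+\frac1{d+1}. \]
This gives $m_n(K)<m_n(T)$ beyond a threshold that depends on $K$ and is not controlled when $K$ approaches a simplex. It therefore does not identify the maximizer for any single $n$.

We prove the conjecture in each dimension for all but finitely many $n$. The distance of $K$ from the class of simplices will be measured by
\[ \delta(K):=\min\{1-V(K)/V(T): T\text{ is a simplex containing }K\}. \]

\begin{theorem}\label{main}
For every $d\ge2$ there are $n_0$ and $c>0$ such that, for all $n\ge n_0$, all convex bodies $K$ and all simplices $T$ in $\R^d$,
\[ m_n(K)\le m_n(T)-c\min\{\delta(K),1/n\}. \]
In particular, $m_n$ is maximal precisely for simplices.
\end{theorem}

By Efron's identity \cite{Ef}, the expected number of vertices of $K_{(n+1)}$ equals $(n+1)(1-m_n(K))$, so it is minimal precisely for simplices. We do not estimate $n_0$. Our method does not reach small $n$, and in particular it does not decide the case $n=d+1$.

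The second theorem is the circumscribed counterpart. Place the origin $o$ at the Santal\'o point of $K$, and let $h_K$ be the support function. Choose $n$ independent half-spaces $\{x:\langle x,u\rangle\le t\}$, $u\in S^{d-1}$, $t\ge h_K(u)$, with distribution proportional to $t^{-(d+1)}\D t\D u$, and denote their intersection by $K^{(n)}$. This is the affine invariant analogue of the models in \cite{BFH,FHZ}.

\begin{theorem}\label{circ}
For every $d\ge2$ there is $n_1$ such that, for $n\ge n_1$, the expected number of facets of $K^{(n)}$ is minimal precisely when $K$ is a simplex.
\end{theorem}

Both theorems come from a deterministic inequality. For $0<v<V(K)$, the centroids of the caps of $K$ of volume $v$ bound a convex body $M_K(v)$. It is known as a zonoid trimmed region \cite{KM} or as the Ulam floating body \cite{HSW}.

\begin{theorem}\label{float}
For every $d\ge2$ there are $v_0,c>0$ such that, for $0<v\le v_0$, all convex bodies $K$ and all simplices $T$ of volume one in $\R^d$,
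\[ V(M_K(v))\le V(M_T(v))-c\min\{\delta(K),v\}. \]
\end{theorem}

The difficulty lies in bodies that differ from a simplex only at the scale $v$. For these, the gain is of order $v$ or less, whereas $1-V(M_T(v))$ is of order $v\log^{d-1}(1/v)$, so asymptotic formulas do not help. Instead, we compare $K$ and $T$ directly, by flattening the boundary of $K$ along the rays from a vertex of $T$. Each such map works only in part of $T$. We combine the $d+1$ maps by a slowly varying partition of unity, and show that the resulting error is small compared with the volume gained where two of the maps disagree.

Some of the ideas are borrowed. The flattening is a projective version of Blaschke's shaking \cite{Bl}. Counting corners by induction on the dimension follows the spirit of \cite{BL,BB,VW}. The link between $m_n$ and $M_K$ (Lemma~\ref{mixture}) combines the classical summation over facets with Dupin's theorem on the surface of buoyancy, and we claim no novelty for it.

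Section~2 provides this link and basic facts on simplices. Section~3 disposes of all bodies that are not extremely close to a simplex. The remaining bodies are treated in Section~4, where Theorems~\ref{float} and \ref{main} are proved. Section~5 contains the proof of Theorem~\ref{circ}, and two elementary lemmas are deferred to the Appendix.

\section{Preliminaries}

Our references for convex and integral geometry are \cite{Sch} and \cite{SW}. A cap of $K$ is the intersection of $K$ with a closed half-space that meets $\inti K$. Square brackets around sets and points denote the convex hull. We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$, where $C$ depends only on $d$ and on parameters that have been fixed, and $A\asymp B$ if $A\ll B\ll A$. The letters $c,C$ denote positive constants of this kind. All estimates, including those written with $o(\cdot)$, are uniform in $K$.

\subsection{Depth and the wet part}
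For $x\in\inti K$, define the depth
\begin{equation}\label{depth}
D_K(x):=\min\Big\{\int_K\ell_+ : \ell\text{ affine},\ \ell(x)=1\Big\},
\end{equation}
where $\ell_+=\max\{\ell,0\}$. The integral is a convex, differentiable and coercive function of the gradient of $\ell$. Differentiation shows that, for a minimizer, the cap $K\cap\{\ell\ge0\}$ has centroid $x$, and hence volume $D_K(x)$. If $x$ is the barycentre of a function $g:K\to[0,1]$, then $\int g=\int g\ell\le D_K(x)$. Thus $\{D_K\ge v\}$ is the convex set of barycentres of such functions with integral $v$, and this set is $M_K(v)$. We call $W_K(v):=\{x\in\inti K:D_K(x)<v\}$ the \emph{wet part} and write $w_K(v)$ for its volume. Clearly, $K\subset T$ implies $D_K\le D_T$.

\begin{lemma}\label{mixture}
Let $V(K)=1$. Then $w_K'(v)\ll v^{-d}$ on $(0,1)$ if $K$ is a simplex, and in general
\[ 1-m_n(K)=\int_0^1w_K(v)\beta_n(v)\D v,\qquad \beta_n(v):=n\binom{n-1}{d}v^d(1-v)^{n-1-d}. \]
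\end{lemma}

\begin{proof}
For $u\in S^{d-1}$, let $t=t(u,v)$ be such that $K\cap\{\langle\cdot,u\rangle\ge t\}$ has volume $v$. Let $S$ be the base of this cap, $A$ its $(d-1)$-volume, $b$ its centroid, and $I=\int_S(x-b)\otimes(x-b)\D x$, regarded as a form on $u^\perp$. If $h=h(u,v)$ is the support function of $M_K(v)$, then $vh$ is the integral of $\langle\cdot,u\rangle$ over the cap. Hence $\partial_vh=-(h-t)/v$.

The gradient of $vh$ in $u$ is the integral of $x$ over the cap. An infinitesimal change of $u$ at constant volume turns the base about $b$, so the Hessian of $vh$ on $u^\perp$ is $I$. Therefore $M_K(v)$ has the curvature function $v^{1-d}\det I$, and
\[ w_K'(v)=v^{-d}\int_{S^{d-1}}(h-t)\det I\D u. \]
This gives the first assertion, since we may take the simplex to be regular.

The increment $V(K_{(n+1)})-V(K_{(n)})$ is the total volume of the pyramids spanned by the new point and the facets visible from it. Write $\Delta$ for the $(d-1)$-volume of $[x_1,\dots,x_d]$. The affine Blaschke--Petkantschin formula \cite[Theorem 7.2.7]{SW} yields
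\[ m_{n+1}-m_n=\binom nd(d-1)!\int_{S^{d-1}}\int(1-v)^{n-d}\,\frac{v(h-t)}d\int_{S^d}\Delta^2\D x_1\cdots\D x_d\D t\D u. \]
Here $S^d$ is the $d$-fold product of $S$. The innermost integral equals $dA\det I/(d-1)!$, and $A\,|{\rm d}t|=|{\rm d}v|$. Consequently,
\[ m_{n+1}-m_n=\int_0^1\binom ndv^{d+1}(1-v)^{n-d}w_K'(v)\D v. \]
We have $m_n\to1$ and $\sum_{k\ge n}\binom kdv^{d+1}(1-v)^{k-d}=\int_v^1\beta_n$, since both sides are the probability of at most $d$ successes in $n$ trials. Summation and integration by parts finish the proof.
\end{proof}

\subsection{Coordinates in a simplex}
From now on $T$ is a regular simplex of volume one. Using barycentric coordinates, we identify it with $\{x\in[0,\infty)^{d+1}:|x|=1\}$, where $|x|:=x_0+\dots+x_d$. Its vertices are $e_0,\dots,e_d$. A nonzero vector $x$ of the orthant represents the point $x/|x|$, and depths of vectors are understood in this sense. Let $\hat K$ be the cone spanned by $K\subset T$. For linear $\ell$,
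\begin{equation}\label{cone}
\int_{\hat K}\ell_+(x)e^{-|x|}\D x=(d+1)\int_K\ell_+.
\end{equation}
Put $\pi(x):=x_0\cdots x_d/|x|^{d+1}$. The set $\{y\in[0,1]^d:y_1\cdots y_d<t\}$ has measure $t\sum_{m<d}\log^m(1/t)/m!$. It follows that, for $0<t\le1/2$,
\begin{equation}\label{product}
V(\{\pi\le t\})\ll t\log^{d-1}(1/t),
\end{equation}
and that the part of this set on which two coordinates are at least $1/(d+1)$ has volume $O(t\log^{d-2}(1/t))$.

Let $F_i$ be the facet $\{x_i=0\}$ and $o_i$ its centroid. Every point of $T\setminus\{e_i\}$ is represented by a vector $\zeta+se_i$ with $\zeta\in F_i$ and $s\ge0$. We speak of the \emph{ray} over $\zeta$ and call $s$ the height. The volume element is $d(1+s)^{-(d+1)}\D s\D\zeta$, where ${\rm d}\zeta$ is the uniform probability measure on $F_i$. For vectors with $\xi_i=0$ we write $\Pi(\xi):=\prod_{k\ne i}\xi_k$. Finally, set
\[ c_0:=\frac1{100(d+2)^3},\qquad b_d:=\frac{(d+1)^d}{d!}. \]

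\begin{lemma}\label{simplex}
Let $y$ have positive coordinates, and let $\ell(x)=\sum_k\lambda_kx_k$ be a minimizer in \eqref{depth} for $D_T(y)$, rescaled so that $\ell(y)=1$.
\begin{itemize}
\item[(a)] $D_T(y)\asymp\pi(y)$.
\item[(b)] $-1\le\lambda_ky_k\le-1+(d+2)^2y_k/|y|$ for all $k$.
\item[(c)] For $\zeta$ in the relative interior of $F_i$, the function $\log D_T(\zeta+se_i)$ is locally Lipschitz in $s\in(0,c_0]$. Its derivative is $1/s+O(1)$ and lies between $1/(2s)$ and $2/s$.
\item[(d)] With $L=\log(1/v)\to\infty$, we have $w_T(v)\le\frac v{b_d}\big(\frac{d+1}{(d-1)!}L^{d-1}+O(L^{d-2})\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) and (b), assume $|y|=1$, and let $\Gamma=T\cap\{\ell\ge0\}$. A nonnegative affine function on $\Gamma$ is at most $d+1$ times its value at the centroid $y$. Thus $x_k\le(d+1)y_k$ and $\ell\le d+1$ on $\Gamma$, which gives $D_T(y)\ll\pi(y)$. If $y_j$ is the largest coordinate, then $y$ is the centre of the box $\{|x_k-y_k|\le y_k/d,\ k\ne j\}\subset T$. This gives the reverse estimate.

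Integration by parts over the orthant shows that $\int x_k(\partial_k\ell_+)e^{-|x|}=\int(x_k-1)\ell_+e^{-|x|}$. In terms of $\Gamma$, this reads
\[ \lambda_ky_k=-1+\frac{d+2}{V(\Gamma)}\int_\Gamma x_k\ell, \]
and (b) follows from $0\le\ell\le d+1$.

For (c), let $y=\zeta+se_i$ and $G(s)=D_T(y)/(1+s)$. By \eqref{depth}, $G(s')\le G(s)/(1+\lambda_i(s'-s))$ for $s'$ close to $s$. Interchanging $s$ and $s'$, we see that $\log G$ is locally Lipschitz with derivative $-\lambda_i$ almost everywhere. Now apply (b).

If $y\in T$ and $y_k\le1/(d+1)$ for all $k\ne j$, then $y$ is the centroid of the simplex $\{\sum_{k\ne j}x_k/y_k\le d+1\}\subset T$. Hence $D_T(y)\ge(d+1)^d\prod_{k\ne j}y_k$. The volume element is $d!\prod_{k\ne j}{\rm d}y_k$, so the $d+1$ regions of this kind give the main term in (d). All other points have two coordinates at least $1/(d+1)$, and they contribute $O(vL^{d-2})$ by (a).
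\end{proof}

\subsection{Bodies inscribed in a simplex}
We say that $K$ is \emph{well placed} if $T$ has minimal volume among the simplices containing $K$. Every convex body has a well placed affine image. A well placed body contains the centroids $o_0,\dots,o_d$ of all facets; see Klee \cite{Kl}. Let $K\ne T$ be well placed, and put
\[ Y:=T\setminus K,\qquad \delta:=V(Y)=\delta(K),\qquad p:=\sup_Y\pi. \]
Then $\{\pi\ge p\}\subset K$. The supremum is attained at a point $z\in\partial K$, which is not the centroid of $T$. A supporting hyperplane of $K$ at $z$ is tangent to the smooth convex body $\{\pi\ge p\}$, so
\begin{equation}\label{tangent}
\sum_{k=0}^dx_k/z_k\ge d+1\qquad\text{for }x\in K.
\end{equation}
Half of a box of volume $\asymp p$ centred at $z$ therefore lies in $Y$. Together with \eqref{product}, this gives
\begin{equation}\label{pdelta}
p\ll\delta\ll p\log^{d-1}(1/p).
\end{equation}

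For $\xi$ in the cone over $F_i$, define
\[ \ph_i(\xi):=\inf\{s\ge0:\xi+se_i\in\hat K\}\in[0,\infty]. \]
We also regard $\ph_i$ as a function on the orthant that does not depend on $x_i$. It is convex and positively homogeneous, and $\ph_i(o_i)=0$. If $\zeta\in F_i$ and $\Pi(\zeta)>2^{d+1}p$, the inclusion $\{\pi\ge p\}\subset K$ shows that
\begin{equation}\label{height}
\ph_i(\zeta)\le2^{d+1}p/\Pi(\zeta),\qquad \zeta+se_i\in\inti\hat K\ \text{ for }\ph_i(\zeta)<s\le1.
\end{equation}
At such a point $\zeta$, the function $\ph_i$ has a supporting linear function.

\section{A uniform lower bound for the wet part}

For an arbitrary convex body $K$ and $x\in\inti K$, let
\[ q_K(x):=\inf\frac{\ell_1(x)\cdots\ell_d(x)}{|\det(\nabla\ell_1,\dots,\nabla\ell_d)|}, \]
where the $\ell_k$ are affine functions that are nonnegative on $K$ and have independent gradients. Take $\ell=d+1-\sum_k\ell_k/\ell_k(x)$ in \eqref{depth} and integrate over the cone $\{\ell_1,\dots,\ell_d\ge0\}$. This gives
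\begin{equation}\label{Dq}
D_K\le b_d\,q_K.
\end{equation}
Put $\omega_K(s):=V(\{q_K<s\})/s$. This quantity does not change if an affine map is applied to $K$ and $s$ is multiplied by the absolute value of its determinant. In the next statement, $t_+^0$ is $1$ for $t>0$ and $0$ otherwise.

\begin{prop}\label{rough}
Let $K\subset\R^d$, $d\ge1$, be a convex body, $s>0$, and $L=\log(V(K)/s)$.
\begin{itemize}
\item[(a)] $\omega_K(s)\ge\frac{d+1}{(d-1)!}(L-C_d)_+^{d-1}$ for a constant $C_d\ge0$.
\item[(b)] For each $\theta\in(0,1)$ there are $\gamma\in(0,1)$ and $L_0$ such that, if $L\ge L_0$ and $\delta(K)\ge\exp(-L+L^{1-\gamma})$, then
\[ \omega_K(s)\ge\frac{d+1}{(d-1)!}L^{d-1}+L^{d-1-\theta}. \]
\end{itemize}
\end{prop}

\begin{proof}
If $d=1$, then $q_K$ is the distance to the nearer endpoint and $\delta(K)=0$, so both assertions hold. Let $d\ge2$, and assume them in dimension $d-1$.

\emph{The contribution of a cap.}
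Write a cap as $\Gamma=K\cap\{t\le t_0\}$, where $t$ is affine, $\|\nabla t\|=1$, $\min_Kt=0$ and $t_0\le\max_Kt$. We call $t$ its \emph{level}. Let $S_\tau=K\cap\{t=\tau\}$ for $0<\tau\le t_0/2$. By separation, an affine function that is nonnegative on $S_\tau$ has an affine extension that is nonnegative on $K$. Taking $t$ as the last function, we get $q_K\le\tau q_{S_\tau}$ on $S_\tau$. By the Brunn--Minkowski inequality, $\tau V_{d-1}(S_\tau)\ge(\tau/t_0)^dV(\Gamma)$, where $V_{d-1}$ is the $(d-1)$-volume. Hence, for $I\subset(0,t_0/2]$,
\begin{equation}\label{slice}
\frac1sV(\{q_K<s,\ t\in I\})\ge\int_I\omega_{S_\tau}(s/\tau)\frac{{\rm d}\tau}\tau\ge\int_Ig(\tau)\frac{{\rm d}\tau}\tau,
\end{equation}
where
\[ g(\tau):=\frac d{(d-2)!}\Big(\log\frac{V(\Gamma)}s-d\log\frac{t_0}\tau-C_{d-1}\Big)_+^{d-2}. \]
For $I=(0,t_0/2]$, the last integral in \eqref{slice} equals
\[ \frac1{(d-1)!}\big(\log(V(\Gamma)/s)-C\big)_+^{d-1}. \]
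We call this the \emph{contribution} of $\Gamma$. If $L\ge1$, omitting an interval of levels $[\tau,e^\rho\tau]$ reduces it by $O(\rho L^{d-2})$. Part (a) now follows from Lemma~\ref{caps}, which provides $d+1$ disjoint caps of volume $\gg V(K)$.

\emph{Preparation for} (b).
Let $\gamma'$ be the exponent belonging to $\theta/3$ in dimension $d-1$. Put
\[ \rho'=L^{1-\theta/3},\quad \rho=L^{1-\theta/4},\quad r=L^{1-\theta/(8d)},\quad \gamma=\tfrac12\min\{\gamma',\theta/(8d)\}. \]
If $\delta(K)\ge e^{-d\rho}$, Lemma~\ref{caps} provides $d+2$ disjoint caps of volume at least $e^{-O(\rho)}V(K)$, and their contributions suffice. So let $K$ be well placed, with $\delta<e^{-d\rho}$. Then $s\asymp e^{-L}$, and by \eqref{pdelta},
\begin{equation}\label{plarge}
s\exp(L^{1-\gamma}/2)\le p\ll e^{-d\rho}.
\end{equation}
The caps $\Gamma_j=K\cap\{x_j\ge3/4\}$ are disjoint and have volume $\gg1$. Together they contribute at least $\frac{d+1}{(d-1)!}L^{d-1}-O(L^{d-2})$. It remains to find an additional $2L^{d-1-\theta}$. Since $(1-\max_Kx_j)^d\le\delta$, we have $\max_Kx_j\ge1-e^{-\rho}$. Order the coordinates so that $z_0\ge z_1\ge\dots\ge z_d$, and let $\eps=(16d)^{-d}$ and $c_*=\eps/(8d)$.

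\emph{Case 1: $z_1\le c_*$.}
By \eqref{tangent}, $\sum_{k\ge1}x_k/z_k\ge d-1/4$ on $K$. Consider the cap
\[ \Gamma=K\cap\Big\{\eps\frac{x_1}{z_1}+\sum_{k\ge2}\frac{x_k}{z_k}\le\frac14\Big\}. \]
On $\Gamma$ we have $x_0>3/4$, $(d-1/2)z_1\le x_1\le z_1/(4\eps)$, and $x_k\le z_k/4$ for $k\ge2$. On the box where $16\eps x_1/z_1\in[1,2]$ and $16dx_k/z_k\in[1,2]$ for $k\ge2$, we have $\pi\ge p$. So this box lies in $\Gamma$, and $V(\Gamma)\gg p$.

Replace $\Gamma_0$ by $K\cap\{\tilde t\le1/4\}$, where $\tilde t=4dx_1+\sum_{k\ge2}x_k$. This is a subset of $\Gamma_0$ of volume $\gg1$. Since $\min_K\tilde t\le\tilde t(z)\le(5d-1)z_1$, we have
\[ z_1\le\tilde t-\min_K\tilde t\ll z_1\qquad\text{on }\Gamma. \]
After omitting an interval of levels of bounded logarithmic length, we may therefore add the contribution of $\Gamma$. By \eqref{plarge}, the net gain is at least $cL^{(1-\gamma)(d-1)}-O(L^{d-2})$, which suffices.

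For the remaining cases, let $\kappa=e^{-2\rho'}$. Let $h$ be the largest value of any $\ph_i$ on the set $Z_i=\{\zeta\in F_i:\zeta_k\ge\kappa\text{ for }k\ne i\}$. Note that \eqref{height} applies on these sets, because $\rho'=o(\rho)$.

\emph{Case 2: $h\ge se^r$.}
Let $h=\ph_i(\zeta)$ with $\zeta\in Z_i$, and let $a(x)=\sum_{k\ne i}A_kx_k$ support $\ph_i$ at $\zeta$. Put $A=\max_kA_k\ge h$. From $a(\zeta)\ge0$ we get $A_k\ge-A/\kappa$. From $\kappa A_k\le a(\zeta+\kappa e_k)\le\ph_i(\zeta+\kappa e_k)$ and \eqref{height} we get $A\ll p\kappa^{-d-1}=o(1)$. Define
\[ b(x)=\sum_{k\ne i}\Big((A_k)_+-\frac A{2d}\Big)x_k,\qquad \Gamma=K\cap\{x_i\le b(x)\}. \]
If $x\in K$ and $x_k\ge1-2e^{-\rho}$ for some $k\ne i$, then
\[ x_i\ge a(x)_+\ge(A_k)_+-o(A)>b(x). \]
If $x_i\ge1-2e^{-\rho}$, then $x_i>b(x)$ because $A=o(1)$. Thus $\Gamma$ avoids the levels $t\le ce^{-\rho}$ of each $\Gamma_j$.

On the other hand, $b(o_i)\ge A/(2d)$ and $\ph_i(o_i)=0$. On $o_i+(Z_i-o_i)/(16d)$, convexity gives $\ph_i\le A/(16d)$, whereas $b\ge A/(2d)-A/(16d)$. Hence $V(\Gamma)\gg A\ge se^r$. We keep only the levels $t\le ce^{-\rho}$ of the $\Gamma_j$ and add the contribution of $\Gamma$. The net gain is at least $cr^{d-1}-O(\rho L^{d-2})\gg L^{d-1-\theta/8}$.

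\emph{Case 3: $z_1>c_*$ and $h<se^r$.}
For $e^{-\rho'}\le\tau\le c_*$, consider the sections $T'=T\cap\{x_0=1-\tau\}$ and $S=K\cap T'$. By \eqref{tangent}, $Y$ contains the convex set $T\cap\{\sum x_k/z_k<d+1\}$. This set contains $e_0$, since $z_0>1/(d+1)$. It also contains the points with
\[ x_0=z_0,\qquad z_d/4\le x_d\le z_d/2,\qquad |x_k/z_k-1|\le c\quad(2\le k<d), \]
because $z_1>c_*$ and $z_d=o(1)$. These points form a set of $(d-1)$-volume $\gg p$. A homothety with centre $e_0$ now shows that $V_{d-1}(T'\setminus S)\gg pV_{d-1}(T')$.

The barycentric coordinates in $T'$ are $x_k/\tau$, $k\ge1$. By the definition of $h$ and by \eqref{height}, the pair $S\subset T'$ satisfies the assumption of Lemma~\ref{facets} with the parameter $h/\tau\le se^{r+\rho'}=o(p)$. Therefore $\delta(S)\gg p$.

The level $t$ of $S$ in $\Gamma_0$ satisfies $t\asymp\tau$, so $L':=\log(tV_{d-1}(S)/s)=L-O(\rho')$. By \eqref{plarge}, $\delta(S)\ge\exp(-L'+(L')^{1-\gamma'})$. For $d=2$ this is impossible, and the case does not occur. For $d\ge3$, the induction hypothesis gives
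\[ \omega_S(s/t)\ge g(t)+\tfrac12L^{d-2-\theta/3}. \]
These levels fill an interval of logarithmic length $\gg\rho'$. By \eqref{slice}, we gain at least $cL^{d-1-2\theta/3}$, which completes the proof.
\end{proof}

Proposition~\ref{rough}(b) with $\theta=1/2$ and $s=v/b_d$, together with \eqref{Dq} and Lemma~\ref{simplex}(d), has the following consequence.

\begin{cor}\label{far}
There is $\gamma\in(0,1)$ such that, if $V(K)=1$, if $L=\log(1/v)$ is sufficiently large, and if $\delta(K)\ge v\exp(L^{1-\gamma})$, then $w_K(v)\ge w_T(v)+v$.
\end{cor}

\section{Bodies close to a simplex}

The main work in this section is the proof of the following complement to Corollary~\ref{far}. Here $K$ is not rescaled, so $V(K)=1-\delta$.

\begin{prop}\label{near}
For every $\gamma\in(0,1)$ there is $c>0$ with the following property. If $L=\log(1/v)$ is sufficiently large and $K\ne T$ is well placed with $\delta\le v\exp(L^{1-\gamma})$, then
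\[ w_K(v)\ge w_T(v)+c\min\{\delta,v\}. \]
\end{prop}

Until the end of Subsection~4.3 we assume these hypotheses, and we abbreviate $W_K=W_K(v)$, $w_K=w_K(v)$, and likewise for $T$.

\subsection{Flattening along rays}
Call $\zeta\in F_i$ \emph{regular} if $\Pi(\zeta)\ge C_0(v+p)$, where $C_0$ is a large constant. For regular $\zeta$, \eqref{height} applies. By Lemma~\ref{simplex}(a),(c), there is a unique $\sigma_i(\zeta)\in(0,c_0/2)$ with $D_T(\zeta+\sigma_i(\zeta)e_i)=v$. Moreover,
\begin{equation}\label{sigma}
\sigma_i(\zeta)\asymp v/\Pi(\zeta),\qquad \ph_i(\zeta)\ll\sigma_i(\zeta)\,p/v.
\end{equation}
When the ray is clear, we write $\sigma$ and $\ph$ for these two numbers. Among the heights at most $c_0$, the ray meets $W_T$ in the interval $(0,\sigma)$. We shall see that it meets $W_K$ in an interval that is essentially as long, and longer if $\ph_i$ is not linear near $\zeta$.

Let $\zeta^{k,\tau}$ be obtained from $\zeta$ by multiplying its $k$th coordinate by $\tau>0$. A vector $\xi$ is called \emph{near} $\zeta$ if $|\xi_k-\zeta_k|\le c_0\zeta_k$ for all $k$, or if $\xi=\zeta^{k,\tau}$ with $k\ne i$, $\zeta_k\le c_0$ and $\tau\le5/2$. Choose a linear function $a$ supporting $\ph_i$ at $\zeta$, and put
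\[ \psi:=\ph_i-a\ge0,\qquad J(\zeta):=\sup_{\xi\text{ near }\zeta}\ \min\Big\{\frac{\psi(\xi)}\sigma,1\Big\}\frac{\Pi(\xi)}{\Pi(\zeta)}\le3. \]

\begin{lemma}\label{shear}
There is $c_1>0$ such that, for regular $\zeta\in F_i$,
\[ \zeta+(\ph+u)e_i\in W_K\qquad\text{whenever }\ 0<u<\sigma\big(1-2\ph+c_1J(\zeta)\big). \]
\end{lemma}

\begin{proof}
We take $c_1\le1/3$, so $u\le2\sigma\le c_0$. Let $y=\zeta+ue_i$, and let $\ell$ be as in Lemma~\ref{simplex}. Then $\lambda_iu\le-0.99$. The linear function $\ell'(x):=\ell(x-a(x)e_i)$ has the value $1$ at $y+\ph e_i$.

The map $x\mapsto x-\ph_i(x)e_i$ sends $\hat K$ injectively into the orthant. It preserves Lebesgue measure and does not increase $|x|$. Since $\ell'(x)=\ell(x-\ph_i(x)e_i)-|\lambda_i|\psi(x)$, we obtain
\begin{equation}\label{jensen}
\int_{\hat K}\ell'_+e^{-|x|}\D x\le\int_{[0,\infty)^{d+1}}(\ell-|\lambda_i|\psi)_+e^{-|x|}\D x.
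\end{equation}

Let $\xi$ be near $\zeta$. By Lemma~\ref{simplex}(b), $\ell(\xi)\ge1+0.99-3/2$, and $\ell\ge1/4$ on the box
\[ B=\{x:0\le x_i\le c_0u,\ |x_k-\xi_k|\le c_0\xi_k\text{ for }k\ne i\}. \]
As $\psi$ is convex and independent of $x_i$, we have $\psi\ge\psi(\xi)$ on at least half of $B$. On this half,
\[ \ell-(\ell-|\lambda_i|\psi)_+\ge\tfrac14\min\{\psi(\xi)/\sigma,1\}. \]
The volume of $B$ is $\asymp u\Pi(\xi)$, whereas $D_T(y)\asymp u\Pi(\zeta)$. Hence \eqref{depth}, \eqref{cone} and \eqref{jensen} give
\[ D_K(y+\ph e_i)\le(1+\ph)(1-c'J(\zeta))D_T(y) \]
with a constant $c'>0$. By Lemma~\ref{simplex}(c), $\log(D_T(y)/v)$ is at most $(u/\sigma-1)/2$ if $u\le\sigma$, and at most $2(u/\sigma-1)$ if $u\ge\sigma$. In both cases $D_K(y+\ph e_i)<v$, provided that $c_1\le c'/2$.
\end{proof}

The next lemma locates rays on which $J$ is not small.

\begin{lemma}\label{crease}
Let $\zeta\in F_i$, with $\Pi(\zeta)/(v+p)$ sufficiently large. Assume that
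\begin{itemize}
\item[(i)] $\zeta_k\ge\eta$ for all $k\ne i$, where $\eta\le1/(2d)$ is fixed, or
\item[(ii)] $\ph_i(\zeta)\Pi(\zeta)\ge p$.
\end{itemize}
Then there is a set of regular points $\zeta'\in F_i$ of measure $\gg\Pi(\zeta)$ such that $\zeta_k'\asymp\zeta_k$ for all $k$ and $J(\zeta')\gg\min\{\ph_i(\zeta)/\sigma_i(\zeta),1\}$. In case {\rm(i)}, the constants depend on $\eta$, and $\zeta_k'\ge\eta/2$ for $k\ne i$.
\end{lemma}

\begin{proof}
Write $\ph=\ph_i(\zeta)$. We first find a segment, at one point of which $\ph_i$ lies at least $c\ph$ below its chord. In case (i), take the segment from $\zeta$ to $o_i-(\zeta-o_i)/(2d)$. At $o_i$, the function $\ph_i$ vanishes, and the chord has height at least $\ph/(2d+1)$.

In case (ii), put $m=4^{d+2}$. If $\zeta_k\ge1/m$ for all $k\ne i$, use case (i). Otherwise choose $k\ne i$ with $\zeta_k<1/m$, and take the segment from $\zeta$ to $\zeta^{k,2m-1}$. At its midpoint, \eqref{height} and homogeneity give
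\[ \ph_i(\zeta^{k,m})\le4^{d+1}p/(m\Pi(\zeta))\le\ph/4, \]
whereas the chord has height at least $\ph/2$.

On either segment, all coordinates are comparable to those of $\zeta$. Divide the segment into $N$ equal steps $b$, where $N$ is a large fixed multiple of $2(2d+1)$. The distinguished point is then a division point. So some division point $\xi$ satisfies
\[ \ph_i(\xi+b)+\ph_i(\xi-b)-2\ph_i(\xi)\ge c\ph/N^2, \]
and $|b_k|\le c_0\xi_k/10$ for all $k$. By homogeneity we may assume $|\xi|=1$.

Let $\zeta'\in F_i$ satisfy $|\zeta_k'-\xi_k|\le c_0\xi_k/10$ for all $k$. Such points form a set of measure $\asymp\Pi(\zeta)$. Both vectors $\xi\pm b$ are near $\zeta'$. For the function $\psi$ belonging to $\zeta'$, the displayed inequality and $\psi(\xi)\ge0$ give $\psi(\xi+b)+\psi(\xi-b)\gg\ph$. This proves the lemma.
\end{proof}

\subsection{Shallow cuts}
We first prove Proposition~\ref{near} when $p\le r_0v$, where $r_0$ is a small constant to be fixed below. By Lemma~\ref{simplex}(a) and \eqref{sigma}, we may assume that $Y\cap\inti T\subset W_T$ and that $\ph<\sigma$ on all regular rays. Since $D_K\le D_T$,
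\begin{equation}\label{new}
w_K-w_T=V(N)-\delta,\qquad N:=W_K\setminus W_T.
\end{equation}
Let $Y(\eta)$ be the set of points of $Y$ with at least two coordinates at most $\eta$. We claim that, for every sufficiently small fixed $\eta\ge r_0$ and all small $v$,
\begin{equation}\label{ridge}
V(N)\ge c\log(1/\eta)\,V(Y(\eta)),
\end{equation}
where $c$ depends only on $d$.

For regular $\zeta\in F_i$, let $Q(\zeta)$ be the set of $x\in T$ such that $x_i\le\sigma$ and, for each $m\ne i$, either $|x_m-\zeta_m|\le c_0\zeta_m$ or $x_m\le\zeta_m\le c_0$. Its volume is $O(v)$. Let $y=\zeta+ue_i$ with $\sigma\le u\le2\sigma$. By Lemma~\ref{simplex}(b), the corresponding function $\ell$ is at least $1/2$ on $Q(\zeta)$. Therefore
\[ D_K(y)\le D_T(y)-\tfrac12V(Y\cap Q(\zeta))\le v(u/\sigma)^2-\tfrac12V(Y\cap Q(\zeta)). \]
So the ray meets $N$ in an interval of length $\gg\sigma V(Y\cap Q(\zeta))/v$. By \eqref{sigma} and Fubini's theorem,
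\begin{equation}\label{count}
V(N)\gg\int_Y\sum_{i=0}^d\int_{\{\zeta\in F_i\text{ regular}:\ x\in Q(\zeta)\}}\frac{{\rm d}\zeta}{\Pi(\zeta)}\D x.
\end{equation}

Fix $x\in Y(\eta)\cap\inti T$. Let $x_i\le x_k$ be its two smallest coordinates and $x_j$ its largest. Since $\pi(x)\le\eta v$, there is $t\ge x_i$ such that the numbers $y_m=\max\{x_m,t\}$ have product $\eta v$. We have $t\ll v^{1/d}$, so $y_k\le\eta$ for small $v$. For a small constant $c_2=c_2(d)$, consider the vectors $\xi$ with
\[ \xi_i=0,\quad \xi_j=y_j,\quad 1\le\frac{\xi_k}{y_k}\le\frac{c_2}\eta,\quad 1\le\frac{\xi_m}{y_m}\le1+c_2\ \ (m\ne i,j,k), \]
and put $\zeta=\xi/|\xi|$. Then $|\xi|=1+O(c_2)$ and $\eta v/t\ll\Pi(\zeta)\ll c_2v/t$. Hence $\zeta$ is regular, $\sigma_i(\zeta)\ge t\ge x_i$, and $x\in Q(\zeta)$.

Up to a constant factor, ${\rm d}\zeta/\Pi(\zeta)$ is Lebesgue measure in the variables $\log(\zeta_m/\zeta_j)$, $m\ne i,j$. So these points $\zeta$ have measure $\gg\log(c_2/\eta)$. For $\eta\le c_2^2$, \eqref{count} now gives \eqref{ridge}.

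By \eqref{new}, we may suppose that $V(N)\le2\delta$. Then \eqref{ridge} yields
\begin{equation}\label{fewridge}
V(Y(\eta))\le C\delta/\log(1/\eta).
\end{equation}
Let $Z_i(\eta)=\{\zeta\in F_i:\zeta_k\ge\eta\text{ for }k\ne i\}$. A point of $Y\setminus Y(\eta)$ has one coordinate $x_i\ll v^{1/d}$, and its other coordinates exceed $\eta$. By \eqref{height}, it lies on a ray over $Z_i(\eta)$ at height at most $\ph$. Thus
\begin{equation}\label{facetmass}
\delta-V(Y(\eta))\le d\sum_i\int_{Z_i(\eta)}\ph_i(\zeta)\D\zeta.
\end{equation}

Fix $\eta_1$ so small that the right-hand side of \eqref{fewridge} is at most $\delta/2$ for $\eta=\eta_1$. By \eqref{facetmass}, $\ph_i(\zeta)\gg\delta$ for some $i$ and some $\zeta\in Z_i(\eta_1)$. Since $\ph<\sigma$, Lemma~\ref{crease}(i) gives a constant $c_3>0$ and a subset of $Z_i(\eta_1/2)$ of measure at least $c_3$ on which $c_1J\sigma\ge c_3\delta$. This constant depends only on $d$ and $\eta_1$. Next fix $\eta_0\le\eta_1/2$ so small that the right-hand side of \eqref{fewridge} is at most $c_3^2\delta/2$ for $\eta=\eta_0$. Finally, fix $r_0\le\eta_0$.

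By Lemma~\ref{shear}, the ray over any $\zeta\in Z_i(\eta_0)$ lies in $N$ for
\[ \sigma\le s<\sigma+(1-2\sigma)\ph+c_1J(\zeta)\sigma. \]
These heights are $O(v)$, so the segments for different $i$ are disjoint. From \eqref{facetmass} we conclude that
\[ V(N)\ge(1-O(v))\big(\delta-V(Y(\eta_0))+c_3^2\delta\big)\ge(1+c_3^2/4)\,\delta. \]
In view of \eqref{new}, this proves Proposition~\ref{near} for $p\le r_0v$.

\subsection{Deep cuts}
Now let $p>r_0v$. By \eqref{pdelta}, $\log(2+p/v)\ll L^{1-\gamma}$. We shall prove that $w_K-w_T\gg v$, so errors of size $o(v)$ may be neglected. Put
\[ \alpha=L^{-1+\gamma/2},\qquad \rho=\log^2L,\qquad \eta=v^{1/(3d)}. \]
Both $e^{-\rho}$ and $e^{-c\alpha L}$ are smaller than any power of $1/L$. We use the partition of unity
\[ \chi_i(x):=\frac{x_i^{-\alpha}}{x_0^{-\alpha}+\dots+x_d^{-\alpha}},\qquad i=0,\dots,d. \]

Let $Z_i=\{\zeta\in F_i:\Pi(\zeta)\ge v^{1-1/(2d)}\}$. Its points are regular, and $\ph+2\sigma\le\eta$ on $Z_i$ by \eqref{sigma}. Moreover,
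\begin{equation}\label{total}
\int_{Z_i}\sigma\D\zeta\ll w_T\ll vL^{d-1}.
\end{equation}
By Lemma~\ref{shear}, $W_K$ contains the sets
\[ A_i:=\{\zeta+(\ph+u)e_i:\zeta\in Z_i,\ 0<u<(1-\sqrt\eta)\sigma\}. \]
The quantity that we gain is
\[ G:=\sum_{i=0}^d\int_{W_K\setminus A_i}\chi_i. \]
We estimate the error in Steps 1 and 2, and $G$ in Step 3.

\emph{Step 1: comparison with the simplex.}
From $w_K=G+\sum_i\int_{A_i}\chi_i$ and \eqref{total},
\begin{equation}\label{wK}
w_K\ge G+d\sum_i\int_{Z_i}\int_0^\sigma\chi_i(\zeta+(\ph+u)e_i)\D u\D\zeta-o(v).
\end{equation}
We also have
\begin{equation}\label{wT}
w_T\le d\sum_i\int_{Z_i}\int_0^\sigma\chi_i(\zeta+ue_i)\D u\D\zeta+o(v).
\end{equation}
Indeed, the points with $\pi<e^{-\rho}v$ have volume $o(v)$ by \eqref{product}. Any other point of $W_T$ that is missing from the $i$th integral satisfies $x_i\ge e^{-\rho}v^{1/(2d)}$. Its smallest coordinate is $O(v^{1/d})$, so $\chi_i\le e^{-c\alpha L}$ there. This proves \eqref{wT}.

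Fix $\zeta\in Z_i$, and write $\bar\chi_k=\chi_k(\zeta+\sigma e_i)$. The interval of heights $[e^{-\rho}\sigma,\ph+2\sigma]$ has logarithmic length $O(L^{1-\gamma})=o(1/\alpha)$. Hence $\chi_k=(1+o(1))\bar\chi_k$ on this part of the ray, for every $k$. Since $s\,\partial_s\chi_i=-\alpha\chi_i(1-\chi_i)$, the inner integrals in \eqref{wK} and \eqref{wT} differ by at most
\[ e^{-\rho}\sigma+2\alpha\bar\chi_i(1-\bar\chi_i)\int_{e^{-\rho}\sigma}^\sigma\log(1+\ph/u)\D u. \]
The last integral is at most $\rho\ph$ if $\ph\le\sigma$, and it is $O(\sigma\log(2+p/v))$ otherwise. Therefore
\begin{equation}\label{compare}
w_K-w_T\ge G-O(L^{-\gamma/2})\sum_{i\ne k}\int_{Z_i}\bar\chi_i\bar\chi_k\min\{\ph,\sigma\}\D\zeta-o(v).
\end{equation}

\emph{Step 2: two directions disagree.}
We show that, for $i\ne k$,
\begin{equation}\label{pair}
\int_{Z_i}\bar\chi_i\bar\chi_k\min\{\ph,\sigma\}\D\zeta\ll G+o(v).
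\end{equation}
Put $\eps=\min\{\ph/\sigma,1\}$. By \eqref{total}, we may ignore the rays with $\eps<e^{-\rho}$. We may also ignore those with $\zeta_k>\sqrt\eta$, since there $\bar\chi_k\le\eta^{\alpha/2}$. It suffices to show that each remaining ray contains a segment of length $\gg\eps\sigma$, at heights between $\ph+\sigma/2$ and $\ph+2\sigma$, that lies in $W_K\setminus(A_i\cap A_k)$. Indeed, on such a segment the integrand of $G$ is $\gg\bar\chi_i\bar\chi_k$.

Define
\[ t=\frac\sigma{\ph+\sigma},\qquad \tau=1-t\Big(1+\frac\eps{20}\Big). \]
As $t\le1/(1+\eps)$, we have $\eps/3\le\tau<1$. Suppose first that
\[ \psi(\zeta^{k,5/2})\ge\eps\sigma/8\qquad\text{or}\qquad\psi(\zeta^{k,\tau})\ge\sigma/8. \]
Then $J(\zeta)\gg\eps$, and $\ph\le\eta=o(\eps)$. By Lemma~\ref{shear}, the points $\zeta+(\ph+u)e_i$ with $\sigma\le u\le(1+c\eps)\sigma$ lie in $W_K\setminus A_i$, as required.

Now suppose that both inequalities fail. The supporting linear function satisfies $a(\zeta^{k,\tau'})=\ph-b(\tau'-1)$ for all $\tau'$, with some number $b$. From $\ph_i(\zeta^{k,5/2})\ge0$ and $\eps\sigma\le\ph$ we get $b\le3\ph/4$. Since $\ph t\le\sigma$, it follows that
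\[ \ph_i(\zeta^{k,\tau})\le\ph+\frac34\cdot\frac{21}{20}\,\sigma+\frac\sigma8=\ph+\frac{73}{80}\,\sigma. \]
Consider the segment of points
\[ x=\zeta+(\ph+u)e_i,\qquad (1-\eps/40)\sigma\le u<(1-\sqrt\eta)\sigma. \]
It has length $\gg\eps\sigma$ and lies in $A_i\subset W_K$. We claim that it avoids $A_k$.

We have $\Pi(\zeta^{k,\tau})\gg e^{-\rho}v^{1-1/(2d)}$, so \eqref{height} applies to the ray over $\zeta^{k,\tau}$. As $u>73\sigma/80$, the vector $\zeta^{k,\tau}+(\ph+u)e_i$ lies in $\hat K$. In other words, $\ph_k(x)\le\tau x_k$. Thus $x':=x-\ph_k(x)e_k$ is obtained from $\zeta+\sigma e_i$ by multiplying the $i$th coordinate by $(\ph+u)/\sigma$ and the $k$th by a factor in $[1-\tau,1]$. Both coordinates remain $O(\sqrt\eta)$. Applying Lemma~\ref{simplex}(c) in the directions $i$ and $k$, we find
\begin{align*}
\frac{D_T(x')}v&\ge(1-O(\sqrt\eta))\,\frac{\ph+u}{\sigma}\,(1-\tau)\\
&\ge(1-O(\sqrt\eta))\Big(1-\frac\eps{40}\Big)\Big(1+\frac\eps{20}\Big)>1,
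\end{align*}
because $\sqrt\eta=o(\eps)$. But $x\in A_k$ would imply $D_T(x')<v$. This proves the claim, and hence \eqref{pair}.

\emph{Step 3: the gain.}
Let $z_i$ be the smallest coordinate of $z$, and let $\zeta\in F_i$ be the base of the ray through $z$. Then $z_i\ll p^{1/d}$, so
\[ \Pi(\zeta)\asymp p/z_i\gg p^{1-1/d}\gg v^{1-1/d}. \]
Since $z\in\partial K$, \eqref{height} shows that $z$ has height $\ph_i(\zeta)$. Thus $\ph_i(\zeta)\asymp z_i$ and $\ph_i(\zeta)\Pi(\zeta)\ge p$. Also $\sigma_i(\zeta)\asymp z_iv/p\ll z_i$.

Lemma~\ref{crease}(ii) gives a subset of $Z_i$ of measure $\gg\Pi(\zeta)$ on which $J\gg1$. By Lemma~\ref{shear}, each ray over this set meets $W_K\setminus A_i$ in a segment of length $\gg\sigma_i(\zeta)$ at heights $O(z_i)$. All other coordinates are $\gg z_i$ there, so $\chi_i\gg1$. Consequently,
\[ G\gg\sigma_i(\zeta)\Pi(\zeta)\gg v. \]
Together with \eqref{compare} and \eqref{pair}, this gives $w_K-w_T\ge(1-o(1))G-o(v)\gg v$. The proof of Proposition~\ref{near} is complete. \qed

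\subsection{Proof of Theorem~\ref{float}}
Take $\gamma$ from Corollary~\ref{far}. By that corollary, we may assume $0<\delta(K)<v\exp(L^{1-\gamma})$. Replace $K$ by a well placed affine image, and put $v'=(1-\delta)v$. The wet part of the original body at level $v$ has volume $w_K(v')/(1-\delta)\ge w_K(v')$. Proposition~\ref{near}, applied with $\gamma/2$ and $v'$, gives
\[ w_K(v')\ge w_T(v')+c\min\{\delta,v\}. \]
It remains to compare $w_T(v')$ with $w_T(v)$. A point $x$ with $v'\le D_T(x)<v$ lies on a regular ray over $F_i$, where $x_i$ is its smallest coordinate. By Lemma~\ref{simplex}(c), its height is between $(1-O(\delta))\sigma$ and $\sigma$. Hence
\[ w_T(v)-w_T(v')\ll\delta\,w_T(v)\ll\delta vL^{d-1}=o(\min\{\delta,v\}), \]
and the theorem follows. \qed

\subsection{Proof of Theorem~\ref{main}}
Let $V(K)=1$ and $\delta=\delta(K)$. For $v\le v_0$, Theorem~\ref{float} gives $w_K(v)-w_T(v)\ge c\min\{\delta,v\}$. For $v>v_0$ we have $w_K(v)-w_T(v)\ge-C\delta$. This is trivial if $\delta\ge1/2$. Otherwise, comparing a well placed image of $K$ with $T$, we obtain
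\[ V(M_K(v))\le\frac{V(M_T((1-\delta)v))}{1-\delta}\le V(M_T(v))+O(\delta), \]
where the last step uses the first assertion of Lemma~\ref{mixture}.

For large $n$, the density $\beta_n$ has mass $\gg1$ on $[1/n,v_0]$ and mass at most $e^{-cn}$ on $[v_0,1]$. By Lemma~\ref{mixture},
\[ m_n(T)-m_n(K)\ge c\min\{\delta,1/n\}-C\delta e^{-cn}. \]
Since $\min\{\delta,1/n\}\ge\delta/n$, the first term dominates for all $n\ge n_0(d)$. \qed

\section{Polarity and circumscribed random polytopes}

\begin{proof}[Proof of Theorem~\ref{circ}]
The polar body $P=K^*$ has its centroid at $o$, and it is a simplex if and only if $K$ is. The map $(u,t)\mapsto u/t$ sends our random half-spaces to independent uniform points $x_1,\dots,x_n$ of $P$, and $K^{(n)}=[o,x_1,\dots,x_n]^*$. The $i$th half-space yields a facet if and only if $x_i$ is a vertex of $[o,x_1,\dots,x_n]$. Therefore the expected number of facets of $K^{(n+1)}$ is
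\[ (n+1)\big(1-m_n(P)-r_n(P)\big),\qquad r_n(P):=\frac{\E\big(V([o_P,P_{(n)}])-V(P_{(n)})\big)}{V(P)}, \]
where $o_P$ is the centroid of $P$. The functional $r_n$ is affine invariant. By Theorem~\ref{main}, it suffices to prove that
\begin{equation}\label{origin}
r_n(P)-r_n(T)\ll n\,\delta(P)\,e^{-cn}.
\end{equation}

After an affine map, any convex body $P$ of volume one contains $2^d$ cubes of volume $\gg1$ with the following property: every set that meets all of them contains a ball of radius $\gg1$ around $o_P$ in its convex hull. Thus $r_n(P)\ll e^{-cn}$, which proves \eqref{origin} if $\delta(P)$ is bounded from below.

Now let $P$ be well placed and $\delta=\delta(P)$ small. Choose the cubes for $T$, inside $\inti T$. They lie in $P$, and the ball contains $o_P$, since $\|o_P-o_T\|\ll\delta$. Take $n$ uniform points in $T$, and replace each point outside $P$ by an independent uniform point of $P$.

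The two volume differences in the definitions of $r_n(P)$ and $r_n(T)$ vanish unless one of the cubes contains no original point. This event has probability $O(e^{-cn})$. On it, they differ by $O(\delta)$ if no point was replaced, and by $O(1)$ in any case. The probability that a cube is empty and some point is replaced is $O(n\delta e^{-cn})$. As $V(P)=1-\delta$, \eqref{origin} follows.
\end{proof}

\section{Appendix}

We supply the two geometric lemmas used in Section~3.

\begin{lemma}\label{caps}
Every convex body $K\subset\R^d$ has $d+1$ pairwise disjoint caps of volume $\gg V(K)$. If $\delta(K)>0$, it has $d+2$ pairwise disjoint caps of volume $\gg\delta(K)^{3d}V(K)$.
\end{lemma}

\begin{proof}
By John's theorem, we may assume $B^d\subset K\subset dB^d$, where $B^d$ is the unit ball. Let $0<\eps<1$. For $u\in S^{d-1}$, let $y(u)$ be a point of $K$ farthest from $-u/\eps$. Then $\langle y(u),u\rangle\ge h_K(u)-d^2\eps/2$.

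The body $K$ lies in a ball of radius $O(1/\eps)$ that has $y(u)$ on its boundary. Consider the cap of $K$ of width $c\eps^3$ at $y(u)$ whose base is parallel to the tangent hyperplane of this ball. For small $c$, it lies within distance $\eps/3$ of $y(u)$. It contains a homothetic copy of $K$ with ratio $\gg\eps^3$, so its volume is $\gg\eps^{3d}$.

Choose a maximal subset $\{y_1,\dots,y_N\}$ of the points $y(u)$ with mutual distances at least $\eps$. The corresponding caps are disjoint. The polytope $P=[y_1,\dots,y_N]$ satisfies $h_P\ge h_K-C\eps$, and so $(1-C\eps)K\subset P$. For a small constant $\eps$, this forces $N\ge d+1$. If $N=d+1$, then $P$ is a simplex and $\delta(K)\ll\eps$. Hence the choice $\eps=c\,\delta(K)$ gives $N\ge d+2$.
\end{proof}

\begin{lemma}\label{facets}
Let $T'\subset\R^m$, $m\ge1$, be a simplex, and let $\eps\ge0$. Suppose that the convex body $S\subset T'$ contains every point of $T'$ for which one barycentric coordinate is at least $\eps$ and all others are at least $1/(4m+4)$. Then
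\[ V(T'\setminus S)\ll(\delta(S)+\eps)\,V(T'). \]
\end{lemma}

\begin{proof}
We may assume that $T'$ is regular of volume one and that $\vartheta=\delta(S)+\eps$ is small. Let $\Sigma\supset S$ be a simplex of minimal volume. Then $V(\Sigma\setminus T')\le V(\Sigma\setminus S)\ll\vartheta$.

Let $F$ be a facet of $T'$, and let $F'$ be the part of $F$ on which the remaining coordinates are at least $1/(2m+2)$. Measure heights along the inner normal of $F$. Over $F'$, the lower boundary of $\Sigma$ is the graph of a function $g$, which is the maximum of the affine functions describing the lower facets of $\Sigma$. The assumption on $S$ gives $g\le C\eps$. Also $\int_{F'}(-g)_+\le V(\Sigma\setminus T')\ll\vartheta$. Hence $|g|\ll\vartheta$ on half of $F'$.

On a subset of measure $\gg1$ of this half, $g$ coincides with a single affine function. That function is then $O(\vartheta)$ on all of $F$. So $\Sigma$ has a facet whose half-space differs by $O(\vartheta)$ from that of $F$. For small $\vartheta$, different facets of $T'$ give different facets of $\Sigma$, and all $m+1$ facets of $\Sigma$ arise in this way. It follows that $V(T'\setminus\Sigma)\ll\vartheta$, and therefore $V(T'\setminus S)\ll\vartheta$.
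\end{proof}

\end{document}
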